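\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ball}{\mathbb B}
\newcommand{\dd}{\mathrm d}
\newcommand{\ini}{\mathrm{in}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dive}{\operatorname{div}}
\title[Blowup for the Maxwell--Dirac system]{Finite-time blowup for the Maxwell--Dirac system in five and more space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the Maxwell--Dirac system on $\R^{1+d}$, with any mass, has smooth finite-energy solutions that break down in finite time whenever $d\geq5$. This is the entire energy-supercritical range. The singularity is modeled on a self-similar solution of the massless five-dimensional system. Infinitely many such solutions, analytic across the backward light cone, are obtained by matching a static core to a perturbation of an explicit singular solution. The required nondegeneracy reduces to two properties of a scalar fourth-order equation. A stable manifold argument restores the mass. No numerical computation is used.
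\end{abstract}
\maketitle

\section{Introduction and main result}

Let $\alpha_0,\alpha_1,\ldots,\alpha_d$ be pairwise anticommuting Hermitian $N\times N$ matrices with square $I$. The usual choice is $N=2^{\lfloor(d+1)/2\rfloor}$. For a spinor $\psi:\R^{1+d}\to\C^N$ and a real potential $(A_0,A)=(A_0,A_1,\ldots,A_d)$, put
\[
 D_t=\partial_t+iA_0,\quad D_j=\partial_j+iA_j,\quad
 E_j=\partial_tA_j-\partial_jA_0,\quad B_{jk}=\partial_jA_k-\partial_kA_j.
\]
With repeated indices summed from $1$ to $d$, the Maxwell--Dirac system of mass $m\in\R$ reads
\begin{equation}\label{eq:MD}
\begin{gathered}
 D_t\psi+\alpha_jD_j\psi+im\alpha_0\psi=0,\\
 \dive E=|\psi|^2,\qquad
 \partial_tE_j-\partial_kB_{kj}=-\langle\psi,\alpha_j\psi\rangle.
\end{gathered}
\end{equation}
It conserves the charge $\int|\psi|^2\,\dd x$ and the indefinite energy
\[
 \int_{\R^d}\Bigl(\Re\langle\psi,-i\alpha_jD_j\psi+m\alpha_0\psi\rangle
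 +\frac12|E|^2+\frac12\sum_{j<k}B_{jk}^2\Bigr)\dd x.
\]
The rescaling
\begin{equation}\label{eq:scaling}
 (\psi,A_0,A)\longmapsto(\ell^{-3/2}\psi,\ell^{-1}A_0,\ell^{-1}A)(t/\ell,x/\ell)
\end{equation}
replaces $m$ by $m/\ell$, and changes charge and energy by the factors $\ell^{d-3}$ and $\ell^{d-4}$. The energy-supercritical dimensions are therefore $d\geq5$.

The study of the Cauchy problem began with the local theory of Gross \cite{Gross}. Large solutions are global in one dimension, by Chadam \cite{Chadam}, and in two dimensions, by D'Ancona and Selberg \cite{DS}. In three dimensions there are global results for small data \cite{Georgiev,FST}, an almost optimal local theory \cite{DFS}, and solitary waves \cite{EGS}. For $d\geq4$, Gavrus and Oh \cite{GO} proved global well-posedness of the massless system for data that are small in the scale-invariant Sobolev norm. These results leave open whether large smooth solutions remain smooth when $d\geq3$. Blowup is known for related models, such as the boson star equation \cite{FL} and Dirac equations without gauge invariance \cite{DO}. We know of no earlier example for \eqref{eq:MD} in any dimension.

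We show that regularity fails for every $d\geq5$. In five dimensions the massless system has an explicit static solution with a point singularity. We construct a regular static solution that oscillates around it at infinity, and we use the oscillation to satisfy the smoothness condition on the light cone. Self-similar profiles of this kind are familiar for the semilinear heat equation \cite{Troy,BQ,CRS}, wave maps \cite{Bizon}, and the focusing wave equation \cite{Kim}. Our matching follows the general plan of \cite{CRS,Kim}. In those problems the profile equation is scalar and of second order. Here it has order four, and the linearization at the singular solution has two nonoscillatory modes in addition to the oscillatory pair. Most of the work consists in controlling them.

By \emph{smooth data} we mean initial values $(\psi^\ini,A^\ini,E^\ini)$ of $(\psi,A,E)$ that belong to every Sobolev space $H^n(\R^d)$ and satisfy $\dive E^\ini=|\psi^\ini|^2$.

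\begin{theorem}\label{thm:main}
Let $d\geq5$ and $m\in\R$. For every sufficiently small $T>0$ there are smooth data, with $\psi^\ini$ and $A^\ini$ compactly supported, for which \eqref{eq:MD} has a smooth solution on the cone
\[
 K_T=\{(t,x):0\leq t<T,\ |x|\leq T-t\}
\]
satisfying
\begin{equation}\label{eq:rate}
 \lim_{t\uparrow T}\,(T-t)^3|\psi(t,0)|^2\in(0,\infty).
\end{equation}
No smooth solution on $[0,T]\times\R^d$, in any gauge, takes these data. In particular their maximal smooth lifespan $T_*$ is at most $T$. If $d=5$ and $m=0$, the data can be chosen so that $T_*=T$ and the solution is self-similar in $K_T$, up to a gauge transformation.
\end{theorem}

The electric field cannot have compact support, since the total charge is positive. The data can be taken arbitrarily small in the energy space; see Corollary~\ref{cor:small}. The profiles are constructed in Sections~\ref{sec:reduction}--\ref{sec:matching}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:blowup}.

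\section{Spherical reduction and the profile equation}\label{sec:reduction}

\subsection{A spinor with radial current}

The spin of a Dirac field usually produces a magnetic field that breaks spherical symmetry. In three dimensions this is avoided by using two fields in a singlet state \cite{FSY}. For $d\geq5$ one field is enough.

\begin{lemma}\label{lem:spinor}
If $d\geq5$, there is a unit vector $\chi\in\C^N$ such that
\[
 \langle\chi,\alpha_k\chi\rangle=0,\qquad
 \langle\chi,\alpha_j\alpha_k\chi\rangle=\delta_{jk}
 \qquad(1\leq j\leq5,\ 1\leq k\leq d).
\]
\end{lemma}
\begin{proof}
The matrices
\[
 S_1=i\alpha_0\alpha_1\alpha_2,\qquad S_2=i\alpha_0\alpha_3\alpha_4,\qquad
 S_3=i\alpha_1\alpha_3\alpha_5
\]
are Hermitian involutions. Any two share exactly one factor, so they commute. Let $\chi$ be a common unit eigenvector. Then $\langle\chi,M\chi\rangle=0$ whenever $M$ anticommutes with some $S_l$.

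The matrix $\alpha_k$ commutes with $S_l$ if it is a factor of $S_l$, and anticommutes otherwise. For $k=1,\ldots,5$, the sets of $l$ for which it is a factor are $\{1,3\}$, $\{1\}$, $\{2,3\}$, $\{2\}$, $\{3\}$. For $k>5$ the set is empty. These six sets are distinct, and none equals $\{1,2,3\}$. Hence each $\alpha_k$, and each product in the statement with $j\neq k$, anticommutes with some $S_l$.
\end{proof}

Write $x=(x',x'')\in\R^5\times\R^{d-5}$, and set $\hat x=(x'/|x'|,0)$ and $\hat\alpha=\hat x_j\alpha_j$. Then $\hat\alpha^2=I$ and $\hat\alpha\alpha_j\hat\alpha=2\hat x_j\hat\alpha-\alpha_j$. For complex functions $F,G$ of $r=|x'|$, the spinor $\psi=(F+G\hat\alpha)\chi$ therefore satisfies
\begin{equation}\label{eq:bilinears}
\begin{gathered}
 |\psi|^2=|F|^2+|G|^2,\qquad
 \langle\psi,\alpha_j\psi\rangle=2\Re(\overline FG)\,\hat x_j,\\
 \alpha_j\partial_j\psi=\bigl(G_r+4G/r+F_r\hat\alpha\bigr)\chi.
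\end{gathered}
\end{equation}

\subsection{Similarity profiles}

Take $m=0$, put $\tau=T-t$ and $y=|x'|/\tau$, and consider
\begin{equation}\label{eq:ansatz}
 \psi=\tau^{-3/2}\bigl(f(y)+g(y)\hat\alpha\bigr)\chi,\qquad
 A_0=\tau^{-1}V(y),\qquad A=0.
\end{equation}
Here $V$ is real. Let $\rho=|f|^2+|g|^2$ and $J=2\Re(\overline fg)$. By \eqref{eq:bilinears}, the Dirac equation and the Gauss law become
\begin{equation}\label{eq:profile}
\begin{aligned}
 (\tfrac32+iV)f+yf'+g'+4g/y&=0,\\
 (\tfrac32+iV)g+yg'+f'&=0,\\
 V''+4V'/y&=-\rho.
\end{aligned}
\end{equation}
The remaining Maxwell equation is $2V'+yV''=J$. Multiplying the first two equations by $\overline f$ and $\overline g$ and adding real parts gives $(y^4(y\rho+J))'=2y^4\rho$. Thus a solution that is regular at zero satisfies
\begin{equation}\label{eq:flux}
 -2V'=y\rho+J,
\end{equation}
and the remaining Maxwell equation follows.

\begin{theorem}[Existence of profiles]\label{thm:profile}
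There is a sequence of solutions of \eqref{eq:profile}, each real analytic on a neighborhood of $[-1,1]$, with $f$ and $V$ even, $g$ odd, and $f(0)>0$. Along this sequence $V(0)\to\infty$.
\end{theorem}

By the parity conditions, each of these profiles defines through \eqref{eq:ansatz} a smooth massless solution on $K_T$, in every dimension $d\geq5$.

\subsection{Removing the phase}

The functions $a=f+g$ and $b=f-g$ satisfy
\begin{equation}\label{eq:ab}
\begin{aligned}
 (1+y)a'&=-(\tfrac32+iV)a-2(a-b)/y,\\
 (1-y)b'&=(\tfrac32+iV)b+2(a-b)/y.
\end{aligned}
\end{equation}
Where $ab\neq0$ and $V'<0$, define
\[
 Z=\gamma-i\theta=\log(a/b),\qquad q=-y^2V',
\]
with $\gamma,\theta$ real. Then $J/\rho=\tanh\gamma$. Equation \eqref{eq:flux} says that $2q=y^2\rho\,(y+\tanh\gamma)$, and the Gauss law says that $(y^2q)'=y^4\rho$. Together with \eqref{eq:ab}, this gives the closed system
\begin{equation}\label{eq:reduced}
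\begin{gathered}
 (1-y^2)Z'=1-2iV-4\cosh Z-\frac4y\sinh Z,\\
 q'=2q\Bigl(\frac1{y+\tanh\gamma}-\frac1y\Bigr),\qquad V'=-\frac q{y^2}.
\end{gathered}
\end{equation}
It has the singular solution
\begin{equation}\label{eq:singular}
 Z=-i\theta_*,\quad q=q_*,\quad V=\frac{q_*}y,\qquad
 \text{where }\theta_*=\arccos\frac14,\quad q_*=\frac{\sqrt{15}}2.
\end{equation}

Near $y=0$ we use instead the variables
\begin{equation}\label{eq:Xdef}
 X=(\theta,\sigma,q,w),\qquad \sigma=y^3\rho=\frac{2yq}{y+\tanh\gamma},\qquad w=yV.
\end{equation}
Put $k=2q/\sigma$ and $Y=y^2$. Then $\tanh\gamma=y(k-1)$ and $\Gamma:=\cosh\gamma=(1-Y(k-1)^2)^{-1/2}$. With a dot denoting $y\,\dd/\dd y$, system \eqref{eq:reduced} becomes
\begin{gather*}
 \dot\theta=\frac{2w-4\Gamma(1+Y(k-1))\sin\theta}{1-Y},\qquad
 \dot k=1-k+\frac{1-4\Gamma k\cos\theta}{\Gamma^2(1-Y)},\\
 \dot q=2q(1/k-1),\qquad \dot w=w-q.
\end{gather*}
We abbreviate this as
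\begin{equation}\label{eq:X}
 \dot X=\mathcal F(Y,X).
\end{equation}
The field $\mathcal F$ is analytic where $\sigma,q>0$, $Y<1$ and $Y(k-1)^2<1$. In particular it is analytic at $Y=0$. The singular solution is the constant $X_*=(\theta_*,2q_*,q_*,q_*)$.

\subsection{Regular solutions at the center and at the cone}

We need the classical theorem of Briot and Bouquet, with parameters.

\begin{lemma}\label{lem:BB}
Let $\mathcal G(s,u,p)$ be analytic near $(0,0,p_0)$, with $\mathcal G(0,0,p)=0$. Assume that no eigenvalue of $M=D_u\mathcal G(0,0,p_0)$ is a positive integer. Then for $p$ near $p_0$ the equation $su'=\mathcal G(s,u,p)$ has a unique analytic solution with $u(0)=0$, and this solution is jointly analytic in $(s,p)$.
\end{lemma}
\begin{proof}
Give the series $\sum_{j\geq1}u_js^j$ the norm $\sum|u_j|\varepsilon^j$. The operator $(s\partial_s-M)^{-1}$ is bounded independently of $\varepsilon$. If $\varepsilon$ and $|p-p_0|$ are small, then $u\mapsto(s\partial_s-M)^{-1}(\mathcal G(s,u,p)-Mu)$ is a contraction of a small ball, and it depends analytically on $p$.
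\end{proof}

At the center we introduce a length $\lambda>0$. Until the end of Section~\ref{sec:matching}, $r$ denotes $y/\lambda$. As functions of $r$, the quantities $(\lambda^{3/2}f,\lambda^{3/2}g,\lambda V)$, which we again call $(f,g,V)$, satisfy
\begin{equation}\label{eq:inner}
\begin{aligned}
 (\tfrac32\lambda+iV)f+\lambda rf'+g'+4g/r&=0,\\
 (\tfrac32\lambda+iV)g+\lambda rg'+f'&=0,\\
 V''+4V'/r&=-|f|^2-|g|^2.
\end{aligned}
\end{equation}
For $c>0$ we impose
\begin{equation}\label{eq:innerdata}
 f(0)=\sqrt c,\qquad g(0)=0,\qquad V(0)=1,\qquad V'(0)=0.
\end{equation}
Lemma~\ref{lem:BB} applies to the real components of $(f-\sqrt c,g,V-1,V')$, with eigenvalues $0$ and $-4$. It yields a solution that is analytic in $(r,\lambda,c)$, including at $\lambda=0$. By uniqueness, $f$ and $V$ are even and $g$ is odd. We choose the branch of $\theta$ with $\theta(0)=0$. The formulas $\sigma=y^3\rho$, $q=-y^2V'$ and $w=yV$ keep their form under this rescaling.

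At the cone, take $(q_1,V_1)$ near $(q_*,q_*)$, and define $Z_1$ near $-i\theta_*$ by $4e^{Z_1}=1-2iV_1$. Apply Lemma~\ref{lem:BB} to \eqref{eq:reduced}, with $s=y-1$ and $u=(Z-Z_1,q-q_1,V-V_1)$. The eigenvalues are $0$, $0$ and $\frac12\pm iV_1$. We obtain a two-parameter analytic family of solutions that are analytic at $y=1$, and it contains \eqref{eq:singular}. For parameters close enough to $(q_*,q_*)$ these solutions exist on a neighborhood of $[\frac12,1]$. We call them the \emph{cone solutions}.

\section{A static solution and its oscillation at infinity}\label{sec:static}

\subsection{The static system}

For $\lambda=0$, the solution of \eqref{eq:inner}--\eqref{eq:innerdata} has $f$ real and $g=-ih$ with $h$ real, where
\begin{equation}\label{eq:static}
 f'=-Vh,\qquad h'+4h/r=Vf,\qquad V''+4V'/r=-f^2-h^2.
\end{equation}
Since $f^2+h^2$ is positive and nonincreasing, this solution exists for all $r\geq0$, and $\sigma,q>0$ for $r>0$. Here $\theta=2\arg(f+ih)$. We write $X_c(r)$ for the corresponding curve \eqref{eq:Xdef}. It tends to zero as $r\to0$. In the variable $s=\log r$ it solves $\dot X=\mathcal F(0,X)$, that is,
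\begin{equation}\label{eq:auto}
 \dot\theta=2w-4\sin\theta,\quad \dot\sigma=(4\cos\theta-1)\sigma,\quad
 \dot q=\sigma-2q,\quad \dot w=w-q.
\end{equation}

Write $X-X_*=(\tilde\theta,\tilde\sigma,\tilde q,\tilde w)$. As long as $0\leq\theta\leq\pi$ and $\sigma>0$, we have
\begin{equation}\label{eq:difference}
 \dot{\tilde\theta}=-\beta_1\tilde\theta+2\tilde w,\quad
 \dot{\tilde\sigma}=-\beta_2\tilde\theta,\quad
 \dot{\tilde q}=\tilde\sigma-2\tilde q,\quad
 \dot{\tilde w}=\tilde w-\tilde q,
\end{equation}
with continuous coefficients $\beta_1(s)\in\R$ and $\beta_2(s)>0$. This is a cyclic feedback system, and we use the sign structure underlying the work of Mallet-Paret and Smith \cite{MPS}. Define the open cones
\[
 \mathcal C_+=\{\tilde\theta>0,\ \tilde\sigma<0,\ \tilde q<0,\ \tilde w>0\},\qquad
 \mathcal C_-=\{\tilde\theta<0,\ \tilde\sigma<0,\ \tilde q>0,\ \tilde w>0\}.
\]
The vector $(\tilde\theta,-\tilde\sigma,-\tilde q,\tilde w)$ solves a linear system with nonnegative off-diagonal coefficients. So does $(-\tilde\theta,-\tilde\sigma,\tilde q,\tilde w)$ after reversing $s$. Hence, while \eqref{eq:difference} holds,
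\begin{equation}\label{eq:cones}
 \text{$\pm\mathcal C_+$ are forward invariant and $\pm\mathcal C_-$ are backward invariant.}
\end{equation}

The linearization $M$ of \eqref{eq:auto} at $X_*$ is given by \eqref{eq:difference} with $\beta_1=1$ and $\beta_2=15$. Its characteristic equation is $(\mu-1)\mu(\mu+1)(\mu+2)=30$. The roots are $\mu_+$, $\mu_-$, $\mu_0$ and $\overline{\mu_0}$, where
\begin{equation}\label{eq:roots}
 \mu_\pm=-\tfrac12\pm\sqrt{\sqrt{31}+\tfrac54},\qquad
 \mu_0=-\tfrac12+i\omega,\qquad \omega=\sqrt{\sqrt{31}-\tfrac54}.
\end{equation}
In particular $2<\mu_+<\frac52$ and $-\frac72<\mu_-<-3$. The vector
\[
 \bigl(2/(\mu+1),\ (\mu+2)(1-\mu),\ 1-\mu,\ 1\bigr)
\]
is an eigenvector for $\mu$. For $\mu=\mu_\pm$ we call it $e_\pm$, and we note that $e_\pm\in\mathcal C_\pm$. Fix an eigenvector $e_0$ for $\mu_0$. We identify $z\in\R^4$ with its coordinates $(z_+,\zeta,z_-)\in\R\times\C\times\R$ in the expansion
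\[
 z=z_+e_++\Re(\zeta e_0)+z_-e_-.
\]
For $z=X-X_*$, the local stable manifold of $X_*$ is an analytic graph $z_+=\varphi(\eta)$ over $\eta=(\zeta,z_-)$; see \cite[Ch.~13]{CL}.

\subsection{The connecting orbit}

\begin{proposition}\label{prop:static}
There is $c_*>0$ such that $X_{c_*}(r)\to X_*$ as $r\to\infty$ and the following hold.
\begin{enumerate}
\item For each sufficiently large $r_1$, the function
\[
 D(c)=z_+-\varphi(\zeta,z_-),\qquad\text{evaluated at }z=X_c(r_1)-X_*,
\]
is positive immediately to the left of $c_*$ and negative immediately to the right.
\item Along $z=X_{c_*}(e^s)-X_*$, the limit of $e^{-\mu_0s}\zeta(s)$ as $s\to\infty$ exists and is nonzero.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the shooting sets.} For small $r$ the orbit lies in $\Omega=\{0<\theta<\pi,\ w>0\}$. It cannot leave through $\theta=0$, because $(r^4h)'=r^4Vf>0$ in $\Omega$. Put
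\[
 H=\sigma(w-2\sin\theta)+\tfrac12q^2-wq.
\]
From \eqref{eq:auto},
\begin{equation}\label{eq:Hdot}
 \dot H=-\tfrac12\sigma\dot\theta+q\dot w=-H-\tfrac12q^2.
\end{equation}
Since $H\to0$ as $s\to-\infty$, we have $H<0$ everywhere. A point with $\theta=\pi$ and $w=0$ has $H=q^2/2$, so the orbit never meets such a point.

Let $I_+$ be the set of $c$ for which the first exit from $\Omega$ is through $\theta=\pi$. Let $I_-$ be the set for which it is through $w=0$, and $I_0$ the set for which there is no exit. These sets partition $(0,\infty)$. Both kinds of exit are transversal, since $\dot\theta=2w>0$ in the first case and $\dot w=-q<0$ in the second. Thus $I_+$ and $I_-$ are open.

After division of $f$ and $h$ by $\sqrt c$, the limit $c\to0$ in \eqref{eq:static} gives $V=1$ and $f=3(\sin r-r\cos r)/r^3$. This $f$ changes sign, so $I_+$ contains all small $c$. With the same normalization and the variable $\tilde r=\sqrt c\,r$, the limit $c\to\infty$ gives $f=1$ and $V=1-\tilde r^2/10$. So $I_-$ contains all large $c$. It follows that $c_*:=\sup I_+$ belongs to $I_0$.

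\emph{Step 2: every orbit with $c\in I_0$ converges to $X_*$.} Since $\dot w\leq w$, we have $w\geq w(s)/e$ on $[s-1,s]$. Integrating the equation for $\theta$ gives $\pi\geq2w(s)/e-4$, so $w$ is bounded. The equation for $w$ then bounds $\int_s^{s+1}q$, and $\dot q\geq-2q$ shows that $q$ is bounded. In the same way the equation for $q$, together with $\dot\sigma\geq-5\sigma$, bounds $\sigma$.

By \eqref{eq:Hdot}, the function $\mathcal L=H+\frac12\sigma(\theta-\theta_*)-\frac12w^2$ satisfies
\[
 \dot{\mathcal L}=-(w-q)^2-\tfrac12\sigma(\theta-\theta_*)(1-4\cos\theta)\leq0
 \qquad(0\leq\theta\leq\pi,\ \sigma\geq0).
\]
It tends to zero as $s\to-\infty$ and is not constant, so its limit at $+\infty$ is negative. On any orbit in the limit set we have $w\equiv q$ and $\sigma(\theta-\theta_*)\equiv0$. Hence $w$ and $q$ are constant and $\sigma=2q$. The case $q=0$ would give $\mathcal L=0$. Therefore $\theta\equiv\theta_*$ and $w=2\sin\theta_*=q_*$, and the limit set is $\{X_*\}$.

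\emph{Step 3: proof of (1).} For large $r_1$, the point $X_{c_*}(r_1)$ lies on the local stable manifold. The function $D$ is then analytic near $c_*$ and vanishes at $c_*$. Let $c$ be close to $c_*$, so that $X_c(r)\in\Omega$ for $0<r\leq r_1$. If $D(c)=0$, then $c\in I_0$.

If $\pm D(c)>0$, the orbit stays near $X_*$ until it approaches the branch of the unstable manifold tangent to $\pm e_+$. Thus $X_c-X_*$ enters $\pm\mathcal C_+$, and by \eqref{eq:cones} it stays there while $X_c\in\Omega$. In these cones $|\tilde w|$ increases, so Step~2 excludes $c\in I_0$. Moreover $w>q_*$ in $\mathcal C_+$, and $\theta<\theta_*$ in $-\mathcal C_+$. Hence $\pm D(c)>0$ implies $c\in I_\pm$.

Points of $I_+$ accumulate at $c_*$ from the left. So $D$ does not vanish identically, its zero at $c_*$ is isolated, and $D>0$ on the left. There are no points of $I_+$ on the right, and so $D<0$ there.

\emph{Step 4: proof of (2).} We have $\dot z=Mz+O(|z|^2)$, and $z=O(e^{-s/3})$ by the stable manifold theorem. Therefore $e^{-\mu_0s}\zeta$ has an integrable derivative, and the limit exists.

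Suppose that it is zero. Integrate the equations for $\zeta$ and $z_+$ from infinity, and the equation for $z_-$ from a finite point. This improves a bound $z=O(e^{-\beta s})$ to $z=O(e^{-2\beta s})$ whenever $\frac12<2\beta<|\mu_-|$. Three iterations give $\beta=8/3$, and one more gives
\[
 z=C_-e^{\mu_-s}e_-+O(e^{-16s/3}).
\]
The equation implies that a nonzero solution tending to zero is bounded below by a positive multiple of $e^{-4s}$ for large $s$. Hence $C_-\neq0$, and $z$ eventually lies in $\mathcal C_-$ or in $-\mathcal C_-$. By \eqref{eq:cones}, $\tilde\sigma$ and $\tilde q$ then have opposite signs for every $s$. But both are negative near $s=-\infty$, where $X_{c_*}\to0$. This contradiction proves (2).
\end{proof}

\section{Construction of the profiles}\label{sec:matching}

\subsection{Nondegeneracy of the singular solution}

The matrix $D_X\mathcal F(Y,X_*)$ is rational in $Y$, with its only pole at $Y=1$, and it equals $M$ at $Y=0$. By \eqref{eq:roots}, no two eigenvalues of $M$ differ by a nonzero integer. The Frobenius theorem \cite[Ch.~4]{CL} therefore gives a fundamental matrix $\Pi(y^2)y^M$ for the linearization of \eqref{eq:X}, where $\Pi$ is holomorphic and invertible in the unit disk and $\Pi(0)=I$. From now on we write
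\[
 X=X_*+\Pi(Y)z.
\]
Then \eqref{eq:X} takes the form
\begin{equation}\label{eq:z}
 \dot z=Mz+\mathcal N(Y,z),\qquad |\mathcal N|\leq C|z|^2,\quad |D_z\mathcal N|\leq C|z|,
\end{equation}
for $0\leq Y\leq\frac14$ and small $z$.

The values of $z$ at $y=\frac12$ along the cone solutions form an analytic surface $\Sigma\subset\R^4$ through zero. Indeed, differentiation with respect to $q_1$ and $V_1$ produces two independent solutions of the linearized system, both analytic at $y=1$. Their values at $y=\frac12$ span the tangent plane $T_0\Sigma$.

\begin{proposition}[Nondegeneracy]\label{prop:nondeg}
The coordinate $z_-$ does not vanish identically on $T_0\Sigma$, and $e_+\notin T_0\Sigma$.
\end{proposition}
\begin{proof}
Linearize \eqref{eq:reduced} at \eqref{eq:singular}, and denote the variations of $\gamma,\theta,q,V$ by $\gamma_1,\theta_1,p,v$. Use the variable $\xi=1/y$, let primes denote derivatives in $\xi$, and put $\mathcal D=(\xi^2-1)\partial_\xi-\xi$. The linearized system is
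\[
 \mathcal D\gamma_1=-\sqrt{15}\,\theta_1,\qquad
 \mathcal D\theta_1=\sqrt{15}\,\gamma_1-2v,\qquad
 p'=\sqrt{15}\,\gamma_1,\qquad v'=p.
\]
Since $\mathcal D^2=(\xi^2-1)^2\partial_\xi^2+1$, it is equivalent to
\begin{equation}\label{eq:fourth}
 (\xi^2-1)^2v''''+16v''=30v.
\end{equation}
Vectors in $T_0\Sigma$ correspond to solutions analytic at $\xi=1$, and $v(1)$, $v'(1)$ can be prescribed freely.

For the first assertion take $v(1)=v'(1)=1$ and set $u=v''$. Then $u(1)=u'(1)=15/8$. Define
\[
 R=\frac12\log\frac{\xi-1}{\xi+1},\qquad
 G=(\xi^2-1)^{3/2}u''=\frac{30v-16u}{\sqrt{\xi^2-1}},\qquad
 F=30(\xi^2-1)^{3/2}u.
\]
The identity $\partial_R\bigl((\xi^2-1)^{-1/2}\phi\bigr)=(\xi^2-1)^{-1/2}\mathcal D\phi$ and equation \eqref{eq:fourth} give
\[
 G_{RR}+15G=F.
\]
The functions $G$, $F$ and their $R$-derivatives are $O(e^{3R})$ as $R\to-\infty$. Variation of constants and an integration by parts yield
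\[
 G(R)=\frac1{15}\int_{-\infty}^R\Bigl(1-\cos\bigl(\sqrt{15}(R-R_1)\bigr)\Bigr)F_R(R_1)\,\dd R_1.
\]
On any interval $[1,\xi_1)$ where $u'>0$, the function $F$ increases. Thus $G\geq0$ there, which means that $u''\geq0$. By continuity, $u'\geq15/8$ on all of $[1,\infty)$, and $v$ grows at least like $\xi^3$. The variation $yv$ of $w$ therefore grows at least like $y^{-2}$ as $y\to0$. Linear solutions with $z_-=0$ are $O(y^{-1/2})$, so this solution has $z_-\neq0$.

For the second assertion, note that the solution corresponding to $e_+$ has
\[
 v=y^{\mu_+-1}\phi(y^2),
\]
where $\phi$ is holomorphic in the unit disk and $\phi(0)\neq0$. Equation \eqref{eq:fourth} is invariant under $\xi\mapsto-\xi$. Hence $\phi$ solves a linear equation in $Y=\xi^{-2}$ whose only finite singular points are $0$ and $1$. If $e_+\in T_0\Sigma$, then $\phi$ is also holomorphic at $Y=1$. It is then unchanged by continuation around either singular point, and so it extends to an entire function. The point $\xi=0$ is an ordinary point of \eqref{eq:fourth}. Thus the continuations of $v$ to the closed upper and lower half-planes in $Y$ are bounded as $Y\to\infty$. Since $\mu_+>1$, we get $\phi=\xi^{\mu_+-1}v\to0$. Liouville's theorem gives $\phi\equiv0$, a contradiction.
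\end{proof}

By Proposition~\ref{prop:nondeg}, the set $T_0\Sigma\cap\{z_-=0\}$ is a line on which $\zeta$ does not vanish identically. After multiplying $e_0$ by a complex constant, we may assume that $\zeta$ is real on this line. Then $(\Re\zeta,z_-)$ are coordinates on $T_0\Sigma$. Near zero the surface $\Sigma$ is therefore given by
\begin{equation}\label{eq:Sigma}
 z_+=h_1(\Re\zeta,z_-),\qquad \Im\zeta=h_2(\Re\zeta,z_-),
\end{equation}
where $h_1,h_2$ are analytic, vanish at zero, and satisfy
\begin{equation}\label{eq:h2}
 |h_2(\Re\zeta,z_-)|\leq C(|z_-|+|\zeta|^2).
\end{equation}

\subsection{Passage near the singular solution}

We describe the long passage near $X_*$ by a boundary value problem of Shilnikov type \cite{Shilnikov}. Given $L\geq1$, put $y=\frac12e^{s-L}$ for $0\leq s\leq L$.

\begin{lemma}\label{lem:passage}
There is $\delta>0$ with the following property. For $|\eta|\leq\delta$ and $L\geq1$, equation \eqref{eq:z} has a solution $z(s;\eta,L)$ on $[0,L]$, depending continuously on $(\eta,L)$, such that $(\zeta,z_-)(0)=\eta$ and the first equation of \eqref{eq:Sigma} holds at $s=L$. As $L\to\infty$, uniformly in $\eta$,
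\begin{equation}\label{eq:passage}
 z_+(0)\to\varphi(\eta),\qquad e^{-\mu_0L}\zeta(L)\to W(\eta),\qquad z_-(L)=O(e^{-L}).
\end{equation}
The function $W$ is continuous. Its value $W(\eta)$ is the limit of $e^{-\mu_0s}\zeta(s)$ along the orbit of \eqref{eq:auto} with $z(0)=(\varphi(\eta),\eta)$.
\end{lemma}
\begin{proof}
Write $\eta=(\eta_0,\eta_-)$ and $\mathcal N=(\mathcal N_+,\mathcal N_0,\mathcal N_-)$. The problem is equivalent to
\begin{align*}
 \zeta(s)&=e^{\mu_0s}\eta_0+\int_0^se^{\mu_0(s-s')}\mathcal N_0\,\dd s',\\
 z_-(s)&=e^{\mu_-s}\eta_-+\int_0^se^{\mu_-(s-s')}\mathcal N_-\,\dd s',\\
 z_+(s)&=e^{\mu_+(s-L)}h_1(\Re\zeta(L),z_-(L))-\int_s^Le^{\mu_+(s-s')}\mathcal N_+\,\dd s'.
\end{align*}
In the argument of $h_1$, substitute the right-hand sides of the first two equations. Use the norm $\|z\|=\sup e^{s/2}|z(s)|$, for which $|\mathcal N|\leq C\|z\|^2e^{-s}$. The resulting map has norm at most $C(\delta+\|z\|^2)$. On a small ball of radius $\varepsilon$ its Lipschitz constant is at most $C\varepsilon$. These constants do not depend on $L$. For small $\delta$ the map is thus a contraction of the ball of radius $2C\delta$. Since $\mu_-<-1$, the second equation gives $z_-(s)=O(e^{-s})$.

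The same argument works for $L=\infty$, with $Y=0$ and without the term $h_1$. It then produces the orbit on the local stable manifold with stable coordinates $\eta$. Suppose now that $(\eta_j,L_j)\to(\eta,L)$, where $L\leq\infty$. The uniform bound and the Arzel\`a--Ascoli theorem give locally uniformly convergent subsequences. By dominated convergence every limit solves the limiting integral equations, so it is their unique fixed point. Dominated convergence also applies to
\[
 e^{-\mu_0L}\zeta(L)=\eta_0+\int_0^Le^{-\mu_0s}\mathcal N_0\,\dd s,
\]
whose integrand is $O(e^{-s/2})$. This proves the continuity statements and \eqref{eq:passage}.
\end{proof}

\subsection{Matching}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Fix $r_1$ so large that Proposition~\ref{prop:static}(1) holds and the stable coordinates of $X_{c_*}(r_1)$ have size less than $\delta/2$. For large $L$ put $\lambda=e^{-L}/(2r_1)$, so that $r=r_1$ corresponds to $s=0$. If $c$ is near $c_*$, the solution of \eqref{eq:inner}--\eqref{eq:innerdata} exists on $[0,r_1]$. It converges there to the static solution as $L\to\infty$, uniformly in $c$. Let
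\[
 \bigl(z_+^\ini(c,L),\eta(c,L)\bigr)
\]
be its $z$-coordinates at $r=r_1$, and denote the limit of $\eta(c,L)$ by $\eta(c)$.

By Proposition~\ref{prop:static}(2), $W_*:=W(\eta(c_*))$ is nonzero. Choose $c_1<c_*<c_2$ such that $D(c_1)>0>D(c_2)$ and
\[
 |\eta(c)|<\tfrac34\delta,\qquad |W(\eta(c))-W_*|\leq\tfrac12|W_*|\qquad(c_1\leq c\leq c_2).
\]
Let $z(s)=z(s;\eta(c,L),L)$ be the solution from Lemma~\ref{lem:passage}. Define the continuous functions
\begin{align*}
 \Delta_1(c,L)&=z_+^\ini(c,L)-z_+(0),\\
 \Delta_2(c,L)&=e^{L/2}\bigl[\Im\zeta(L)-h_2(\Re\zeta(L),z_-(L))\bigr].
\end{align*}
By \eqref{eq:h2} and \eqref{eq:passage}, uniformly on $[c_1,c_2]$,
\[
 \Delta_1=D(c)+o(1),\qquad \Delta_2=\Im\bigl(e^{i\omega L}W(\eta(c))\bigr)+o(1)
 \qquad(L\to\infty).
\]
For a large integer $j$, consider the rectangle
\[
 c_1\leq c\leq c_2,\qquad |\omega L+\arg W_*-j\pi|\leq\pi/2.
\]
The function $\Delta_1$ has opposite signs on the sides $c=c_1$ and $c=c_2$. The function $\Delta_2$ has opposite signs on the other two sides. By the Poincar\'e--Miranda theorem they have a common zero in the rectangle.

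At this zero, the condition $\Delta_1=0$ says that $z$ continues the solution that is regular at the center. The condition $\Delta_2=0$ says that $z(L)\in\Sigma$, so $z$ is in turn continued by a cone solution. Thus $(Z,q,V)$ extends analytically from $y=\lambda r_1$ to a neighborhood of $y=1$. With $b=ae^{-Z}$, the first equation of \eqref{eq:ab} is a linear equation for $a$ whose coefficient is analytic on this interval. It extends $a$ and $b$, and hence $f$ and $g$. Equations \eqref{eq:profile} persist by analytic continuation. Finally $f(0)=\lambda^{-3/2}\sqrt c>0$, and $V(0)=1/\lambda$ tends to infinity with $j$.
\end{proof}

\section{The mass term and construction of blowup}\label{sec:blowup}

\subsection{Local solutions in the temporal gauge}

The substitution $(\psi,A_0,A)\mapsto(e^{i\phi}\psi,0,A-\nabla\phi)$, where $\partial_t\phi=A_0$, puts a smooth solution in the temporal gauge. It does not change $|\psi|$, and it preserves the data if $\phi(0)=0$. In this gauge $U=(\psi,A,E,B)$ satisfies
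\begin{equation}\label{eq:temporal}
\begin{gathered}
 \partial_t\psi+\alpha_j\partial_j\psi=-iA_j\alpha_j\psi-im\alpha_0\psi,\qquad \partial_tA=E,\\
 \partial_tE_j-\partial_kB_{kj}=-\langle\psi,\alpha_j\psi\rangle,\qquad
 \partial_tB_{jk}=\partial_jE_k-\partial_kE_j.
\end{gathered}
\end{equation}
The quantities $B-\dd A$ and $\dive E-|\psi|^2$ are independent of time. A solution of \eqref{eq:temporal} for which they vanish initially therefore solves \eqref{eq:MD}.

System \eqref{eq:temporal} is symmetric hyperbolic. Its principal part has constant coefficients and speeds at most one, and its nonlinearity is polynomial. We use the standard consequences of the energy inequality and of the algebra property of $H^n$ for $n>d/2$; see \cite[Ch.~16]{Taylor}. Data in $H^n$ generate a unique maximal solution. This solution continues, and keeps any higher Sobolev regularity of its data, as long as it is bounded. On compact time intervals it depends smoothly on the data and on $m$. The same statements hold on backward light cones, with data prescribed on the base.

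Fix a profile from Theorem~\ref{thm:profile}, take $T=1$, and put $\nu=V(0)$. Apply to \eqref{eq:ansatz} the gauge function
\[
 \phi=-\nu\log\tau+\int_0^y\frac{V(y_1)-\nu}{y_1}\,\dd y_1.
\]
The result is a smooth massless solution $U_*$ of \eqref{eq:temporal} on $K_1$. It is invariant under
\begin{equation}\label{eq:renorm}
 U(t,x)\longmapsto\bigl(2^{-3/2-i\nu}\psi,\ \tfrac12A,\ \tfrac14E,\ \tfrac14B\bigr)\Bigl(\frac{1+t}2,\frac x2\Bigr).
\end{equation}
In general, \eqref{eq:renorm} takes solutions of mass $m$ to solutions of mass $m/2$.

\subsection{Adding the mass}

The mass term breaks the scale invariance, and it need not preserve the ansatz of Section~\ref{sec:reduction}. We treat it as a decaying perturbation, without any symmetry. As in \cite{MRRS,Kim}, it is enough to know that only finitely many directions are unstable in a high Sobolev norm. Let $\Ball$ be the unit ball of $\R^d$, and define
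\[
 (\mathcal Pu)(x)=x\int_0^1s^{d-1}u(sx)\,\dd s.
\]
Then $\dive\mathcal Pu=u$. Since $\|u(s\,\cdot)\|_{H^n(\Ball)}\leq s^{-d/2}\|u\|_{H^n(\Ball)}$ for $0<s\leq1$, the operator $\mathcal P$ is bounded on $H^n(\Ball)$.

\begin{proposition}\label{prop:mass}
If $|m|$ is sufficiently small, then \eqref{eq:MD} has a smooth solution on $K_1$ with $A_0=0$ such that
\[
 (1-t)^3|\psi(t,0)|^2\to f(0)^2\qquad(t\uparrow1).
\]
The initial values of $(\psi,A,E-\mathcal P|\psi|^2)$ lie in a bounded subset of a finite-dimensional subspace of $C^\infty(\overline\Ball)$. This subset does not depend on $m$.
\end{proposition}
\begin{proof}
\emph{Step 1: a map with a fixed point.} For a large integer $n$, let $\mathcal H$ be the real Hilbert space of triples $(\psi,A,E^\circ)\in H^n(\Ball)$ with $\dd A\in H^n(\Ball)$ and $\dive E^\circ=0$. Dilation followed by mollification shows that its smooth elements are dense. The polynomial map
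\[
 \iota(\psi,A,E^\circ)=(\psi,\ A,\ E^\circ+\mathcal P|\psi|^2,\ \dd A)
\]
is a bijection from $\mathcal H$ onto the set of $H^n$ data satisfying both constraints. Its inverse is also polynomial. Let $\iota(u_*)=U_*(0)$. We give $\mathcal H$ the equivalent norm $\|v\|=\|D\iota(u_*)v\|_{H^n(\Ball)}$.

Solve \eqref{eq:temporal} in the cone up to $t=\frac12$, and then apply \eqref{eq:renorm}. This defines a smooth map $\mathcal R(u,m)$ from a neighborhood of $(u_*,0)$ in $\mathcal H\times\R$ into $\mathcal H$, with $\mathcal R(u_*,0)=u_*$. Write
\[
 \mathcal R(u_*+v,m)=u_*+Sv+\mathcal Q(v,m),\qquad S=D_u\mathcal R(u_*,0).
\]
Then
\begin{equation}\label{eq:Q}
 \|\mathcal Q(v,m)\|\leq C(\|v\|^2+|m|),\qquad \|D_v\mathcal Q(v,m)\|\leq C(\|v\|+|m|).
\end{equation}

\emph{Step 2: the spectrum of $S$.} Let $\widetilde U$ solve the linearization of \eqref{eq:temporal} at $U_*$. Denote by $I_n(t)$ the $L^2$ norm of the collection of its spatial derivatives of order $n$ on $\{|x|\leq1-t\}$. The principal coefficients are constant, so every commutator term contains at most $n-1$ derivatives of $\widetilde U$. The energy inequalities of orders $n$ and $n-1$ give
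\[
 I_n(\tfrac12)\leq C_0I_n(0)+C_n\|\widetilde U(0)\|_{H^{n-1}(\Ball)}.
\]
Here $C_0$ depends only on the supremum of the zeroth-order coefficients for $t\leq\frac12$, and not on $n$. The rescaling \eqref{eq:renorm} multiplies $I_n$ by at most $2^{d/2-n}$. Fixing $n$ large, we obtain
\[
 \|Sv\|\leq\tfrac18\|v\|+C\|D\iota(u_*)v\|_{H^{n-1}(\Ball)}.
\]
By Rellich's theorem, the last term is at most $\frac18\|v\|$ on a closed subspace of finite codimension. Thus $S$ is the sum of a finite-rank operator and an operator of norm at most $\frac14$. Outside the closed disk of radius $\frac14$, its spectrum consists of isolated eigenvalues of finite multiplicity.

Choose $\kappa\in(\frac12,1)$ such that no eigenvalue has modulus $\kappa$. Let $P_u$ be the real, finite-rank spectral projection for the eigenvalues of larger modulus, and let $P_s=I-P_u$. For some $\kappa_1<\kappa<\kappa_2$,
\begin{equation}\label{eq:dichotomy}
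 \|S^jP_s\|\leq C\kappa_1^j,\qquad \|S^{-j}P_u\|\leq C\kappa_2^{-j}\qquad(j\geq0).
\end{equation}
By density there is a linear map $\Lambda$ from the range of $P_u$ into the smooth elements of $\mathcal H$ such that $P_u\Lambda=I$.

\emph{Step 3: a decaying orbit with smooth data.} Given a sequence $(v_j)_{j\geq0}$, put $\mathcal Q_l=\mathcal Q(v_l,2^{-l}m)$ and $p=-\sum_{l\geq0}S^{-1-l}P_u\mathcal Q_l$. Consider the equations
\[
 v_j=S^jP_s\Lambda p+\sum_{0\leq l<j}S^{j-1-l}P_s\mathcal Q_l-\sum_{l\geq j}S^{j-1-l}P_u\mathcal Q_l.
\]
Use the norm $\sup_j\kappa^{-j}\|v_j\|$. By \eqref{eq:Q} and \eqref{eq:dichotomy}, the right-hand side is a contraction of a ball of radius $C|m|$ when $|m|$ is small. Its fixed point satisfies
\[
 v_{j+1}=Sv_j+\mathcal Q_j,\qquad v_0=P_s\Lambda p+p=\Lambda p,\qquad \|v_j\|\leq C|m|\kappa^j.
\]
The data $\iota(u_*+v_0)$ are smooth and have the stated form. Their solution exists on every slab $1-2^{-j}\leq t\leq1-2^{-j-1}$ of $K_1$, and it is smooth by persistence of regularity. After $j$ applications of \eqref{eq:renorm}, its restriction to this slab differs from $U_*$ by $O(\kappa^j)$ in $H^n$, and hence uniformly. Since the spinor of $U_*$ satisfies $(1-t)^3|\psi(t,0)|^2=f(0)^2$, the limit follows.
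\end{proof}

\subsection{Finite-energy data and the singularity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $T$ so small that Proposition~\ref{prop:mass} applies with mass $mT$. Extend the initial values $(\psi,A,E^\circ)$ from $\overline\Ball$ to $C_c^\infty(\R^d)$, using a fixed linear extension on the finite-dimensional space in that proposition. Define the electric field on $\R^d$ by
\begin{equation}\label{eq:extend}
 E=E^\circ+\mathcal P\bigl(|\psi|^2-\dive E^\circ\bigr).
\end{equation}
It satisfies the Gauss law and agrees with the original field on $\overline\Ball$. It is smooth, and outside a large ball it is homogeneous of degree $1-d$. Hence it belongs to every $H^n(\R^d)$.

Rescale by \eqref{eq:scaling} with $\ell=T$. We obtain smooth data for mass $m$, and a solution on $K_T$ satisfying \eqref{eq:rate}. Suppose that a smooth solution on $[0,T]\times\R^d$ had the same data. In the temporal gauge it would agree with ours on $K_T$, by uniqueness. Then $|\psi(t,0)|$ would be bounded, contrary to \eqref{eq:rate}. Thus $T_*\leq T$.

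Now let $d=5$ and $m=0$. By scaling we may take $T=1$. The profile is defined slightly beyond $y=1$. Multiply the spinor and the potential of $U_*(0)$ by a radial cutoff that equals one on $\overline\Ball$ and is supported where they are defined, and set $E=\mathcal P|\psi|^2$. The resulting solution equals $U_*$ in $K_1$ for $t<T_*$.

Consider the fields for which $\psi=(F+G\hat\alpha)\chi$ with $F,G$ radial, $A$ and $E$ are radial multiples of $\hat x$, and $B=0$. They form a closed subspace of $H^n(\R^5)$. By \eqref{eq:bilinears}, it is preserved by both the linear flow and the nonlinearity of \eqref{eq:temporal}. The solution therefore stays in this subspace.

Suppose that $T_*<1$, and put $r=|x|$ and $r_0=1-T_*$. For $t<T_*$ the solution is bounded on $r\leq r_0$, where it equals $U_*$. For $r\geq r_0$, the Gauss law and conservation of charge give $|E|\leq Cr^{-4}$. Hence $A$ is bounded there too, because $\partial_tA=E$. The Dirac equation gives
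\[
 (\partial_t\pm\partial_r\pm iA\cdot\hat x)\bigl(r^2(F\pm G)\bigr)=\pm\frac2r\,r^2(F\mp G).
\]
The term containing $A$ does not affect the modulus. Integration along characteristics and Gronwall's inequality bound $r^2(F\pm G)$ on $r\geq r_0$ in terms of its initial values and its values at $r=r_0$. Thus $U$ is bounded on $[0,T_*)\times\R^5$ and continues past $T_*$. This contradiction shows that $T_*=1$.
\end{proof}

\begin{corollary}\label{cor:small}
Let $d\geq5$, $m\in\R$ and $\frac12\leq s<\frac{d-3}2$. There is a sequence of smooth data that tends to zero in $H^s\times H^{s+1/2}\times H^{s-1/2}$ and whose smooth lifespans tend to zero. In particular this holds in the energy space, where $s=\frac12$.
\end{corollary}
\begin{proof}
Before rescaling, the data constructed with \eqref{eq:extend} are bounded in every Sobolev norm, uniformly as $T\to0$. After rescaling, their norm in the stated space is $O(T^{(d-3)/2-s})$, and their lifespan is at most $T$.
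\end{proof}

The endpoint $s=(d-3)/2$ is the scale-invariant exponent in the small-data theorem of \cite{GO}. Corollary~\ref{cor:small} shows that, for $d\geq5$, smallness at a lower exponent does not imply global regularity.

\section{Concluding remarks}

The construction rests on two sign properties. The invariant cones \eqref{eq:cones} force the static solution to oscillate around the singular one. The convexity argument for \eqref{eq:fourth} shows that the most singular mode can be adjusted by varying the data on the light cone.

We make no claim that the blowup is stable, and we do not count the unstable directions in Proposition~\ref{prop:mass}. Except when $d=5$ and $m=0$, we also do not exclude an earlier singularity outside $K_T$. Dimensions three and four are not covered. Both Lemma~\ref{lem:spinor} and the profile use five spatial directions, and the argument says nothing about large-data regularity in those two cases.

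\begin{thebibliography}{99}

\bibitem{Bizon} P. Bizo\'n, \emph{Equivariant self-similar wave maps from Minkowski spacetime into 3-sphere}, Comm. Math. Phys. \textbf{215} (2000), 45--56.

\bibitem{BQ} C. J. Budd and Y.-W. Qi, \emph{The existence of bounded solutions of a semilinear elliptic equation}, J. Differential Equations \textbf{82} (1989), 207--218.

\bibitem{Chadam} J. M. Chadam, \emph{Global solutions of the Cauchy problem for the (classical) coupled Maxwell--Dirac equations in one space dimension}, J. Funct. Anal. \textbf{13} (1973), 173--184.

\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.

\bibitem{CRS} C. Collot, P. Rapha\"el and J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. \textbf{260} (2019), no. 1255.

\bibitem{DFS} P. D'Ancona, D. Foschi and S. Selberg, \emph{Null structure and almost optimal local well-posedness of the Maxwell--Dirac system}, Amer. J. Math. \textbf{132} (2010), 771--839.

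\bibitem{DO} P. D'Ancona and M. Okamoto, \emph{Blowup and ill-posedness results for a Dirac equation without gauge invariance}, Evol. Equ. Control Theory \textbf{5} (2016), 225--234.

\bibitem{DS} P. D'Ancona and S. Selberg, \emph{Global well-posedness of the Maxwell--Dirac system in two space dimensions}, J. Funct. Anal. \textbf{260} (2011), 2300--2365.

\bibitem{EGS} M. J. Esteban, V. Georgiev and E. S\'er\'e, \emph{Stationary solutions of the Maxwell--Dirac and the Klein--Gordon--Dirac equations}, Calc. Var. Partial Differential Equations \textbf{4} (1996), 265--281.

\bibitem{FSY} F. Finster, J. Smoller and S.-T. Yau, \emph{Particle-like solutions of the Einstein--Dirac--Maxwell equations}, Phys. Lett. A \textbf{259} (1999), 431--436.

\bibitem{FST} M. Flato, J. C. H. Simon and E. Taflin, \emph{Asymptotic completeness, global existence and the infrared problem for the Maxwell--Dirac equations}, Mem. Amer. Math. Soc. \textbf{127} (1997), no. 606.

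\bibitem{FL} J. Fr\"ohlich and E. Lenzmann, \emph{Blowup for nonlinear wave equations describing boson stars}, Comm. Pure Appl. Math. \textbf{60} (2007), 1691--1705.

\bibitem{GO} C. Gavrus and S.-J. Oh, \emph{Global well-posedness of high dimensional Maxwell--Dirac for small critical data}, Mem. Amer. Math. Soc. \textbf{264} (2020), no. 1279.

\bibitem{Georgiev} V. Georgiev, \emph{Small amplitude solutions of the Maxwell--Dirac equations}, Indiana Univ. Math. J. \textbf{40} (1991), 845--883.

\bibitem{Gross} L. Gross, \emph{The Cauchy problem for the coupled Maxwell and Dirac equations}, Comm. Pure Appl. Math. \textbf{19} (1966), 1--15.

\bibitem{Kim} J. Kim, \emph{Self-similar blow up for energy supercritical semilinear wave equation}, arXiv:2211.13699.

\bibitem{MPS} J. Mallet-Paret and H. L. Smith, \emph{The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems}, J. Dynam. Differential Equations \textbf{2} (1990), 367--421.

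\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{Shilnikov} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR-Sb. \textbf{3} (1967), 353--371.

\bibitem{Taylor} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, 2nd ed., Springer, 2011.

\bibitem{Troy} W. C. Troy, \emph{The existence of bounded solutions of a semilinear heat equation}, SIAM J. Math. Anal. \textbf{18} (1987), 332--336.

\end{thebibliography}
\end{document}
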